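\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}

\title{Quintic fields of a given discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are $O_\epsilon(|D|^{71/80+\epsilon})$ quintic fields of discriminant $D$. The previously recorded exponent, $199/200$, comes from the error term in the count of all quintic fields. We fibre Bhargava's parametrization into lattices of rank seven and apply the determinant method in each fibre.
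\end{abstract}

\maketitle

\section{Introduction}

A basic question in arithmetic statistics is how many number fields can share a discriminant. Let $N_n(D)$ be the number of isomorphism classes of fields of degree $n$ and discriminant $D$. Duke's discriminant multiplicity conjecture \cite{Du98} predicts that $N_n(D)\ll_{n,\epsilon}|D|^\epsilon$. It implies the $\ell$-torsion conjecture for class groups \cite{PTW21}, and it is open for every $n\ge3$. In degrees $3$ and $4$, class field theory leads to exponents well below $1$. Quintic fields are in general not solvable, and here the known bound is obtained by differencing the asymptotic count of all fields of discriminant at most $|D|$. The best result recorded in Pierce's survey \cite{P22}, which asks for an improvement, is $N_5(D)\ll_\epsilon|D|^{199/200+\epsilon}$. We work directly with the fields of one discriminant and prove the following.

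\begin{theorem}\label{main}
For every nonzero integer $D$ and every $\epsilon>0$,
\[
 N_5(D)\ll_\epsilon |D|^{\frac{71}{80}+\epsilon}.
\]
In particular $N_5(D)\ll|D|^{8/9}$.
\end{theorem}

The theorem is unconditional, and there is no restriction on the signature, the Galois group or the factorization of $D$. It does not reach the conjectured bound $|D|^\epsilon$, which remains open. For a fundamental discriminant $D$, it bounds the number of unramified $A_5$-extensions of $\bQ(\sqrt D)$ with Galois group $S_5$ over $\bQ$.

\subsection{Discussion of method}
A quintic field corresponds to a quadruple $(A,B,C,E)$ of integral alternating $5\times5$ matrices, whose entries typically have size $R\asymp|D|^{1/40}$. Fix $A,B,C$. The discriminant is then a form $F$ of degree $10$ in $E$, and it depends only on $E$ modulo $A,B,C$. In this quotient there are seven variables, each typically ranging over an interval of length $R^{10/7}$.

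We count the solutions of $F=D$ on four-dimensional slices of the quotient. Two facts make the determinant method efficient there. First, $F$ takes values of size $R^{40}$ on a small box. Its coefficients are therefore very large, and this lowers the degree of the auxiliary polynomial. Second, $F=0$ is the branch divisor of a general projection of the Grassmannian $\Gr(2,5)$. This lets us choose slices in which a given solution lies on no line or conic and, outside an exceptional set, on no surface of degree below $10$. It remains to show that the cusp is negligible, and that the quotient lattice is rarely lopsided and the content of $F$ rarely large.

\subsection{Background and related work}
Bhargava parametrized quintic rings in \cite{B08} and counted quintic fields in \cite{B10}. Shankar and Tsimerman \cite{ST14} obtained a power saving error term, from which the exponent $199/200$ is deduced; see \cite{EPW17,P22}. The survey \cite{P22} also covers degrees $3$ and $4$. Alberts \cite{A26} bounds multiplicities of odd $\mathrm{PGL}_2(\mathbb F_q)$-extensions by means of Serre's modularity conjecture. Our treatment of the cusp starts from the reducibility criteria of \cite{B10}. Removing the cusp and then averaging over translates of a small box of lattice points is a device also used by Hough and Lee \cite{HL22} for binary cubic forms.

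The determinant method is due to Bombieri and Pila \cite{BP89}, Heath-Brown \cite{HB02} and Salberger \cite{S23}. It was applied to class groups in \cite{BSTTTZ}. The gain from large coefficients was found by Ellenberg and Venkatesh \cite{EV05} and developed by Walsh \cite{W15}. We use it in the form given by Castryck, Cluckers, Dittmann and Nguyen \cite{CCDN}, together with the estimates of Binyamini, Cluckers and Kato \cite{BCK} for varieties of large degree.

\section*{Notation}
Implied constants depend at most on $\epsilon$, whose value may change from line to line. Varieties are over $\bC$. Curves and surfaces are irreducible, and the degree of an affine variety is that of its projective closure. For an integer polynomial $f$, we write $\|f\|$ for the largest absolute value of a coefficient and $f_i$ for the homogeneous part of degree $i$. The content of $f$ is the greatest common divisor of its coefficients, and $f$ is primitive if its content is $1$. We assume throughout that $D$ is the discriminant of some quintic field.

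\section{Background}

\subsection{Quadruples of alternating matrices}
Let $V_\bZ=\bZ^4\otimes\wedge^2\bZ^5$. Write its elements as $v=(A,B,C,E)$, with entries $a_{ij},b_{ij},c_{ij},e_{ij}$ for $1\le i<j\le5$. The group $G=\GL_4\times\SL_5$ acts on $V$. We recall some facts from \cite{SK77,B08,B10}.

The discriminant is an absolutely irreducible integral form of degree $40$, and $\Disc(gv)=\det(g_4)^{10}\Disc(v)$ for $g=(g_4,g_5)$. In particular it has degree $10$ in each of the four matrices. The set $\Disc\ne0$ is one orbit of $G(\bC)$, with finite stabilizers, and its real points form three orbits of $G(\bR)$.

Let $\Gr\subset\bP^9$ be the variety of alternating matrices of rank $2$. It has dimension $6$ and degree $5$. If $\Disc(v)\ne0$, the four matrices span a $\bP^3$ which meets $\Gr$ transversally in five points, and these points span the $\bP^3$. Such a $v\in V_\bZ$ is \emph{irreducible} if the five points are conjugate over $\bQ$. Distinct quintic fields of discriminant $D$ give distinct $G(\bZ)$-orbits of irreducible $v$ with $\Disc(v)=D$.

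Call a triple $(A,B,C)$ \emph{nondegenerate} if no nontrivial complex linear combination of $A,B,C$ has rank at most $2$. The first three matrices of an irreducible $v$ are nondegenerate, because a rational plane containing one of the five points would contain them all.

\subsection{Reduction to boxes}
Put $R=C_0|D|^{1/40}$, where $C_0$ is a large absolute constant. Consider
\[
 t=\big(\operatorname{diag}(R^{\alpha_1},\dots,R^{\alpha_4}),\operatorname{diag}(R^{\beta_1},\dots,R^{\beta_5})\big),\qquad \sum\alpha_k=\sum\beta_i=0,
\]
where the differences $p_k=\alpha_{k+1}-\alpha_k$ and $q_i=\beta_{i+1}-\beta_i$ are nonnegative integer multiples of $1/\log R$. If $\chi$ is the $(i,j)$ entry of the $k$th matrix, set $\rho(\chi)=1+\alpha_k+\beta_i+\beta_j$. The forty numbers $\rho(\chi)$ have sum $40$. Let $\cB_t$ be the box defined by $|\chi|\le R^{\rho(\chi)}$ for all $\chi$, and let $N(t)$ be the number of irreducible $v\in\cB_t$ with $\Disc(v)=D$. Define
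\begin{align*}
 \Delta&=\sum_{k<l}(\alpha_l-\alpha_k)+\sum_{i<j}(\beta_j-\beta_i)
 =3p_1+4p_2+3p_3+4q_1+6q_2+6q_3+4q_4,\\
 \eta&=-\alpha_1=\tfrac14(3p_1+2p_2+p_3),\\
 \theta&=-\beta_1-\beta_2=\tfrac15(3q_1+6q_2+4q_3+2q_4).
\end{align*}
Then
\begin{equation}\label{basic}
 r:=\min_\chi\rho(\chi)=\rho(a_{12})=1-\eta-\theta,\qquad \Delta\ge4\eta+5\theta.
\end{equation}

\begin{lemma}\label{seven}
If $N(t)\ne0$, then $\rho(\chi)\ge0$ for each of
\[
 \chi=a_{25},\ a_{34},\ b_{15},\ b_{24},\ c_{14},\ c_{23},\ e_{13}.
\]
There are $O(\log^7R)$ values of $t$ with $N(t)\neq0$.
\end{lemma}

\begin{proof}
If $\rho(\chi)<0$, then $\chi$ vanishes on the integer points of $\cB_t$, and so does every coordinate obtained from $\chi$ by lowering $k$, $i$ or $j$. For the seven listed coordinates this is incompatible with irreducibility, by \cite[Lemmas 9 and 10]{B10}. In the first six cases $(A,B,C)$ is degenerate, and in the last a $4\times4$ Pfaffian factors over $\bQ$.

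Averaging the inequalities for $a_{25},a_{34},b_{24},c_{14},e_{13}$ with weights $3,1,1,2,2$ gives
\[
 \eta+\theta-\tfrac19(5p_1+4p_2+2p_3+5q_1+10q_2+7q_3+3q_4)\le1.
\]
Every $p_k$ and $q_i$ has a positive coefficient on the left, so all of them are $O(1)$.
\end{proof}

We will prove the following estimate.

\begin{proposition}\label{boxprop}
Uniformly in $t$, we have $N(t)\ll R^{\frac{71}{2}+\Delta+\epsilon}$.
\end{proposition}

This implies Theorem \ref{main}. Indeed, by reduction theory \cite[\S2.1]{B10}, each orbit of discriminant $D$ contains a $v$ for which $t^{-1}v$ has entries $O(|D|^{1/40})$, for some $t$ as above. There are at least $R^\Delta$ lower triangular unipotent $n\in G(\bZ)$ for which $t^{-1}nt$ has entries of size at most $1$. If $C_0$ is large, all the points $nv$ lie in $\cB_t$. Stabilizers have bounded order, so the orbit has $\gg R^\Delta$ points in $\cB_t$. Hence
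\[
 N_5(D)\ll\sum_tR^{-\Delta}N(t)\ll R^{\frac{71}2+\epsilon}.
\]

\subsection{The cusp}

\begin{lemma}\label{cusp}
If $r<0$ and $N(t)\ne0$, then $\cB_t$ contains $O(R^{36+\Delta})$ integer points.
\end{lemma}

\begin{proof}
Put $w=-r$ and $\delta(\chi)=\max(0,-\rho(\chi))\le w$. The box contains $O(R^{40+\sum\delta(\chi)})$ integer points. Since $1=\eta+\theta-w$, we must show that
\begin{equation}\label{budget}
 \sum_\chi\delta(\chi)\le\Delta-4=4w+2p_2+2p_3+\tfrac15(8q_1+6q_2+14q_3+12q_4).
\end{equation}
If $q_2\ge w$, only $a_{12},b_{12},c_{12},e_{12}$ contribute, and the sum is at most $4w$.

Suppose that $q_2<w$. By Lemma \ref{seven}, at most thirteen coordinates contribute. Each of $a_{12},a_{14},b_{12}$ contributes at most $w$, and $\delta(a_{13})=w-q_2$. Comparing the other nine with the coordinates in Lemma \ref{seven} gives
\begin{gather*}
 \delta(a_{15})\le q_1,\quad\delta(a_{24})\le q_4,\quad\delta(a_{23})\le q_3+q_4,\\
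 \delta(b_{14})\le p_2,\quad\delta(b_{23})\le q_3,\quad\delta(b_{13})\le p_2+p_3,\quad
 \delta(c_{13})\le p_3,\quad\delta(e_{12})\le q_2,\\
 \delta(c_{12})\le q_2+\min(q_1,q_3)\le q_2+\tfrac15q_1+\tfrac45q_3.
\end{gather*}
The total is at most $4w+2p_2+2p_3+\frac15(6q_1+5q_2+14q_3+10q_4)$, which proves \eqref{budget}.
\end{proof}

\subsection{The geometry of a fibre}\label{geometry}
Fix a nondegenerate triple $(A,B,C)$, and let $U=\wedge^2\bC^5/\langle A,B,C\rangle$, a space of dimension $7$. The function $E\mapsto\Disc(A,B,C,E)$ descends to a form $F$ of degree $10$ on $U$. Let
\[
 Y=\{x\in U:F(x)=D\}.
\]

By \cite{SK77}, the group $\GL_3\times\SL_5$ has an open orbit on triples, and its complement is an irreducible hypersurface. The degenerate triples form an invariant hypersurface, cut out by the Chow form of $\Gr$. So the open orbit consists exactly of the nondegenerate triples. It follows that $F\ne0$, and that up to linear isomorphism $Y\subset U$ is independent of the triple and of $D$. In this subsection we scale so that $D=1$.

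Identify $\bC^5$ with the representation $\Sym^4$ of $\SL_2$, so that $\wedge^2\bC^5=\Sym^6\oplus\Sym^2$. The highest weight vector of the summand $\Sym^2$ has rank $4$, so this summand contains no matrix of rank $2$. Taking it as $\langle A,B,C\rangle$, we see that $\SL_2$ acts on $U$ as on binary sextics, and that it preserves $F$.

Projection from the plane spanned by $A,B,C$ is a finite map $\pi:\Gr\to\bP(U)$ of degree $5$. It is \'etale wherever $F\ne0$.

\begin{lemma}\label{branch}
The restriction of $F$ to a general plane in $\bP(U)$ is irreducible, and it defines a curve whose only singularities are nodes and ordinary cusps. The variety $Y$ contains no line.
\end{lemma}

\begin{proof}
The preimage of a general plane is a smooth quintic del Pezzo surface. Since the triple lies in the open orbit, $\pi$ restricts to a general projection of this surface to $\bP^2$. The ramification curve has class twice the hyperplane class, and hence has degree $10$. By \cite[Theorem 1.1]{CF11}, the ramification curve of a general projection of a smooth surface maps birationally onto an irreducible curve with only nodes and cusps. This curve has degree $10$ and $F$ vanishes on it. The first claim follows.

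Suppose that $Y$ contains a line. Its closure in $\bP(U)$ is a line $L$ on which $F$ vanishes at only one point $z$. The linear section $\pi^{-1}(L)$ of $\Gr$ is connected and of pure dimension one. It is \'etale over $L\setminus\{z\}\cong\bA^1$, so it consists of five lines which can meet only over $z$. Each has just one point over $z$. By connectedness they pass through a common point $P$, and so they lie in the projective tangent space $T_P\cong\bP^6$. An unramified fibre of $\pi$ spans a $\bP^3$ containing the centre of projection, so the centre is a plane in $T_P$. But $\Gr\cap T_P$ has dimension $4$, and therefore meets this plane. This contradicts nondegeneracy.
\end{proof}

\begin{lemma}\label{cover}
For a general three-dimensional subspace $\Pi'\subset U$, the surface $Y\cap\Pi'$ is not covered by curves of degree at most $9$.
\end{lemma}

\begin{proof}
The projective closure of $Y\cap\Pi'$ is the surface $S:w^{10}=f(x,y,z)$, where $f=F|_{\Pi'}$. Its singular points lie over the nodes and cusps of $f=0$. Its dualizing sheaf is $\mathcal O(6)$, generated in the chart $z=1$ by $dx\wedge dy/w^9$. For a quintic form $Q$, the section $wQ$ gives the form $Q\,dx\wedge dy/w^8$. This form is square integrable: the function $|f|^{-2c}$ is integrable near a node or cusp for $c<5/6$, and here $c=4/5$. It therefore extends to a resolution $\widetilde S$. Thus $K_{\widetilde S}-5h$ is effective, where $h$ is the hyperplane class.

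Consider a family of curves of degree $e$ covering $S$, and let $g$ be the geometric genus of a general member $\Gamma$. Adjunction for a covering family gives
\begin{equation}\label{genus}
 2g-2\ge K_{\widetilde S}\cdot\Gamma\ge5e.
\end{equation}
Since $2g-2\le e(e-3)$, we have $e\ge8$. In particular $S$ contains only finitely many lines and conics.

Suppose that $e$ is $8$ or $9$. A nonplanar curve satisfies Castelnuovo's bound $2g-2\le e^2/2-2e$, which contradicts \eqref{genus}. So the general members are planar, and they occupy infinitely many planes. Each of these planes also contains a residual line or conic of $S$. One such residual curve lies in infinitely many planes, so it is a line. It does not lie in $w=0$, because $f$ is irreducible. Hence $Y$ contains a line, contrary to Lemma \ref{branch}.
\end{proof}

\begin{lemma}\label{divisor}
Every irreducible $\SL_2$-invariant subvariety $W\subset Y$ of dimension $5$ has degree at least $6$.
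\end{lemma}

\begin{proof}
The closure of $Y$ is the cyclic cover $w^{10}=F$ of $\bP(U)$. The closure of $W$ maps onto an irreducible invariant hypersurface $P=0$. The degree $k$ of this map is the order of the stabilizer of $W$ in $\mu_{10}$, and $\deg W=k\deg P$. A nonconstant invariant of binary sextics of degree at most $5$ has degree $2$ or $4$, and the quadratic invariant is unique up to scaling. So if $\deg W\le5$, then $(\deg P,k)$ is $(2,1)$, $(2,2)$ or $(4,1)$.

In each case the cone $P=0$ is normal. For the quadric this is clear. A non-normal quartic would be singular along an irreducible invariant subvariety of codimension $2$ in $\bP^6$. This subvariety has degree at most $3$, because an irreducible plane quartic has at most three singular points. It spans $\bP^6$, because $U$ is an irreducible representation. It is thus a variety of minimal degree, and it lies on exactly three independent quadrics. But the constituents of $\Sym^2U^*$ have dimensions $13,9,5,1$, so there is no invariant subspace of dimension $3$.

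The function $w^k$ descends to the cone $P=0$, and it is integral over the coordinate ring. By normality it is the restriction of a form $P'$ of degree $k$, and $F\equiv (P')^{10/k}\bmod P$. By complete reducibility we may take $P'$ to be invariant. In each of the three cases this forces $P'\equiv0\bmod P$. Then $P$ divides $F$, contrary to Lemma \ref{branch}.
\end{proof}

Let $\Sigma$ be the set of $x\in Y$ such that, for every four-dimensional subspace $\Pi\subset U$, the slice $Y\cap(x+\Pi)$ contains a surface of degree at most $9$ through $x$. The condition on $(x,\Pi)$ is closed, since Chow varieties are projective. So $\Sigma$ is closed, and it is $\SL_2$-invariant. The number and the degrees of its components are absolute constants.

Say that $\mathbf y=(y_1,\dots,y_4)\in U^4$ is \emph{good for} $x\in Y$ if it spans a four-dimensional space $\Pi$ with the following properties.
\begin{enumerate}[(a)]
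\item The form $F|_\Pi$ is irreducible.
\item No curve of degree at most $2$ in $Y\cap(x+\Pi)$ passes through $x$.
\item If $x\notin\Sigma$, no surface of degree at most $9$ in $Y\cap(x+\Pi)$ passes through $x$.
\item If $x\in\Sigma$, then $x$ lies on a component of $\Sigma\cap(x+\Pi)$ which is a point, a curve, or a surface of degree at least $6$.
\end{enumerate}

\begin{proposition}\label{good}
For every $x\in Y$, the quadruples which are not good for $x$ lie in a hypersurface of $U^4$ of degree $O(1)$.
\end{proposition}

\begin{proof}
The conditions are constructible in $(x,\mathbf y)$. It is therefore enough to show that, for each $x$, they hold for general $\Pi$. Property (a) follows from Lemma \ref{branch}, and (c) follows from the definition of $\Sigma$.

For (b), only smooth conics need to be excluded. The spaces $\Pi$ for which $x+\Pi$ contains a given conic through $x$ have codimension $6$. If (b) failed for general $\Pi$, the conics of $Y$ through $x$ would form a family of dimension at least $6$. Since $\dim Y=6$, a positive-dimensional subfamily would pass through a second fixed point. By bend and break \cite[Proposition 3.2]{De01}, it would have a degenerate limit, and $Y$ would contain a line through $x$. This contradicts Lemma \ref{branch}.

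For (d), we first show that $\Sigma\ne Y$. Take $\Pi'$ as in Lemma \ref{cover} and a four-dimensional $\Pi\supset\Pi'$. If $\Sigma=Y$, every $x\in Y\cap\Pi'$ lies on a surface of degree at most $9$ in $Y\cap\Pi$. This surface is not the surface $Y\cap\Pi'$, which has degree $10$. Its intersection with $\Pi'$ therefore contains a curve of degree at most $9$ through $x$. This contradicts Lemma \ref{cover}.

So each component $W$ of $\Sigma$ through $x$ has dimension at most $5$. If $\dim W\le4$, a general slice through $x$ meets $W$ in dimension at most $1$. If $\dim W=5$, apply Bertini's theorem to the projection from $x$, whose image has dimension at least $4$. It shows that a general slice meets $W$ in an irreducible surface of degree $\deg W$. This degree is at least $6$ by Lemma \ref{divisor}.
\end{proof}

\subsection{The determinant method}

\begin{lemma}\label{aux}
Let $n\in\{2,3\}$, and let $f\in\bZ[u_1,\dots,u_{n+1}]$ be primitive and absolutely irreducible, of degree $d$. Let $X\ge1$ and $1\le H\le\|f_d\|$. There is a polynomial, not divisible by $f$, which vanishes at all integer zeros of $f$ in $[-X,X]^{n+1}$ and has degree
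\[
 \ll d^6\log(2XH)\Big(1+\big(XH^{-\frac1{nd}}\big)^{d^{-1/n}}\Big).
\]
\end{lemma}

\begin{proof}
Put $\lambda=1/(nd^{1+1/n})$. Let $\Phi$ be a primitive irreducible form of degree $d$ in $n+2$ variables. By \cite[Theorem 3.1.1]{CCDN}, its rational zeros of height at most $T$ are zeros of a form, not divisible by $\Phi$, of degree
\[
 \ll d^4\Big(T^{(n+1)d\lambda}\,\frac{1+\log\|\Phi\|}{\|\Phi\|^{\lambda}}+\log2T\Big).
\]
We pass to the affine case as in \cite{EV05}. Choose a prime $p\asymp X+d$ with $p>X+d$. After a translation by an integer vector in $[0,d]^{n+1}$, we may assume that $p\nmid f(0)$. The form $\Phi(u_0,u)=\sum_ip^if_i(u)u_0^{d-i}$ is then primitive and irreducible. It satisfies $\Phi(p,u)=p^df(u)$ and $\|\Phi\|\ge p^dH$. Hence
\[
 (1+\log\|\Phi\|)\|\Phi\|^{-\lambda}\ll d^2\log(2XH)\,(p^dH)^{-\lambda}.
\]
Take $T=p$, and note that $p^{d^{-1/n}}\ll X^{d^{-1/n}}$.
\end{proof}

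The next lemma is \cite[Corollary 8 and Proposition 9]{BCK}. In (i), the case of a curve not defined over $\bQ$ follows by intersecting it with a conjugate.

\begin{lemma}\label{bck}
There are absolute constants $\kappa,\kappa'$ with the following properties.
\begin{enumerate}[\rm(i)]
\item For $X\ge1$, a curve of degree $e$ in $\bA^4$ has $O(e^2X^{1/e+\epsilon})$ integer points in $[-X,X]^4$.
\item Let $X$ be large. If a surface in $\bA^3$ is defined over $\bQ$ and has degree $e$ with $(\log X)^{\kappa'}<e<X$, then its integer points in $[-X,X]^3$ lie on $O((\log X)^\kappa)$ hypersurfaces of degree $e-1$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{surface}
Let $Z\subset\bA^4$ be a surface of degree $e$, and let $X\ge1$. The number of integer points of $Z$ in $[-X,X]^4$ which lie on no line or conic of $Z$ is
\[
 \ll(eX)^\epsilon\Big(e^4X^{\frac2{\sqrt e}}+e^2X^{\frac1{\sqrt e}+\frac13}\Big).
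\]
\end{lemma}

\begin{proof}
We claim that the integer points lie in a union of curves and points of $Z$ of total degree $M\ll(eX)^\epsilon e^2X^{1/\sqrt e}$. If $Z$ is not defined over $\bQ$, intersect it with a conjugate.

Otherwise, take a smooth point of $Z$ and form the cone over the closure of $Z$ with that vertex. The cone has degree at most $e$, so some point at infinity with integer coordinates $O(e)$ lies off it. Projection from this point is finite on $Z$ and has a fibre consisting of one reduced point. It therefore maps $Z$ birationally onto a surface of degree $e$ in $\bA^3$. The integer points map to integer points of size at most $X'\asymp eX$, where we may take $X'$ large and greater than $e$. Apply Lemma \ref{aux} with $H=1$ if $e\le(\log X')^{\kappa'}$, and Lemma \ref{bck}(ii) otherwise. In both cases we obtain a hypersurface of degree $\ll(eX)^\epsilon eX^{1/\sqrt e}$ which contains the points and does not contain $Z$. The claim follows from B\'ezout's theorem.

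By Lemma \ref{bck}(i), the curves of degree between $3$ and $1/\epsilon$ contribute $O(MX^{1/3+\epsilon})$ points. Those of larger degree contribute $O(M^2X^{2\epsilon})$.
\end{proof}

\section{Proof of Theorem \ref{main}}

It remains to prove Proposition \ref{boxprop}. Suppose first that $r<0$ and $N(t)\ne0$. Fix all coordinates except $e_{45}$, with $(A,B,C)$ nondegenerate. Varying $e_{45}$ adds to $E$ multiples of a matrix of rank $2$, so it traces out a line in $U$. By Lemma \ref{branch}, at most $10$ values of $e_{45}$ give discriminant $D$. Since $\rho(e_{45})\ge1$, Lemma \ref{cusp} gives $N(t)\ll R^{35+\Delta}$, which is sufficient.

From now on $r\ge0$. All sides of $\cB_t$ are then at least $1$, and $\cB_t$ contains $\asymp R^{40}$ integer points. Write $\cB_t=\cB'\times K$, where $\cB'$ is the box for $(A,B,C)$ and $K$ is the box for $E$.

Let $(A,B,C)\in\cB'$ be a nondegenerate integer triple. Put
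\[
 \Lambda=\wedge^2\bZ^5\cap\langle A,B,C\rangle,\qquad\cL=\wedge^2\bZ^5/\Lambda\subset U.
\]
Give $\cL\otimes\bR$ the norm $|\cdot|$ whose unit ball is the image of $K$. We attach two numbers $\gamma$ and $\sigma$ to the triple. Let $R^\gamma$ be the content of $F$ on $\cL$, which is also the content of $\Disc(A,B,C,E)$ as a polynomial in $E$. Let
\[
 R^\sigma=\min\Big\{\max_{i<j}|\xi_{ij}|R^{\rho(e_{ij})}:\ 0\ne\xi\in\bZ^{10},\ \xi\cdot A=\xi\cdot B=\xi\cdot C=0\Big\}.
\]
Then $\sigma\ge1-\theta\ge0$. Up to a constant factor, $R^\sigma$ is the first minimum of the dual of $\cL$. By transference, $\cL$ has a basis $\ell_1,\dots,\ell_7$ with $|\ell_i|\ll R^{-\sigma}$.

\begin{lemma}\label{fibre}
Let $0\le s\le\min(\sigma,\frac{10}7)$. The number of integer matrices $E\in K$ with $\Disc(A,B,C,E)=D$ is
\[
 \ll R^\epsilon\vol(K)\min\Big(R^{-\frac{63}{20}s+\frac\gamma{15}},\ R^{-\frac73s}\Big).
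\]
\end{lemma}

\begin{proof}
Put $X=R^s$. We may assume that there is a solution. Let $x_*\in\cL$ be its image, so that $|x_*|\le1$.

\emph{Choice of directions.} Let $T\ge10$ be a large integer depending only on $\epsilon$, and let
\[
 \cG=\Big\{\sum n_i\ell_i:n_i\in\{1,\dots,T\}\Big\}.
\]
The discriminant is invariant under $t$, so $F\ll|D|$ on the unit ball. Since $F$ has bounded degree, it follows that $|F|\ge|D|/2$ on a ball of radius $\gg1$ about $x_*$. Choose $y'\in\cL$ within $O(1/X)$ of $C_1x_*/X$, where $C_1$ is large in terms of $T$. Then every $y_1\in y'+\cG$ satisfies
\[
 |y_1|\ll X^{-1},\qquad|F(y_1)|\asymp|D|X^{-10}.
\]

The form $F^*=R^{-\gamma}F$ is primitive. Taking tenth differences shows that the greatest common divisor of its values divides $10!$. Put $Q=10!\,T!$. By the Chinese remainder theorem, there is a $y''\in\cL$ with coordinates in $[0,Q)$ such that
\[
 v_p(F^*(y))\le v_p(10!)\qquad\text{for all }p\le T\text{ and }y\in y''+Q\cG.
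\]
A prime $p>T$ divides $F^*(y)$ for a proportion at most $10/T$ of these $y$. So for fixed $y_1$, the primes $p>T$ contribute on average at most $\frac{10}T\log|F(y_1)|$ to $\log\gcd(F(y_1),F^*(y))$. Hence at least half of the $y_2\in y''+Q\cG$ satisfy
\begin{equation}\label{gcd}
 \gcd(F(y_1),F(y_2))\le10!\,R^\gamma|F(y_1)|^{20/T}\ll R^{\gamma+\epsilon}.
\end{equation}

Let $\cF$ be the set of $\mathbf y\in(y'+\cG)\times(y''+Q\cG)\times\cG\times\cG$ satisfying \eqref{gcd}. It has $O(1)$ elements, and all their vectors have norm $O(1/X)$. It makes up at least half of a grid with $T$ values in each of $28$ coordinates. For large $T$ it is therefore not contained in any of the hypersurfaces of Proposition \ref{good}. So for every $x\in Y$, some $\mathbf y\in\cF$ is good for $x$.

\emph{Counting on a slice.} Fix $x_0\in\cL$, and fix $\mathbf y\in\cF$ spanning a four-dimensional space which satisfies (a). Let $J$ be the number of $u\in\bZ^4\cap[-X,X]^4$ such that $x=x_0+\sum u_iy_i$ lies on $Y$ and $\mathbf y$ is good for $x$. We show that
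\begin{equation}\label{slice}
 J\ll R^\epsilon\min\big(X^{\frac{17}{20}}R^{\frac\gamma{15}},\ X^{\frac53}\big).
\end{equation}
By (b), none of the points counted lies on a line or conic of $Y$ in the slice.

The intersection of $\Sigma$ with the slice has $O(1)$ components, each of degree $O(1)$. By (d), Lemma \ref{bck}(i) and Lemma \ref{surface}, the points of $\Sigma$ contribute $O(X^{2/\sqrt6+\epsilon})$. This is acceptable, as $2/\sqrt6<17/20$.

For the other points, let $f$ be the polynomial $F(x_0+\sum u_iy_i)-D$ divided by its content. It is absolutely irreducible by (a). Before the division, the coefficients of $u_1^{10}$ and $u_2^{10}$ are $F(y_1)$ and $F(y_2)$. So \eqref{gcd} gives
\[
 \|f_{10}\|\gg R^{40-10s-\gamma-\epsilon}.
\]
Since $s\le10/7$,
\[
 s-\frac{40-10s-\gamma}{30}=\frac43(s-1)+\frac\gamma{30}\le\frac{2s}5+\frac\gamma{30}.
\]
Apply Lemma \ref{aux} with $n=3$ and $d=10$, and use $10^{-1/3}<\frac12$. The points lie on surfaces in $f=0$ of total degree
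\[
 M\ll X^{\frac15}R^{\frac\gamma{60}+\epsilon}.
\]
By (c), only surfaces of degree at least $10$ matter. We apply Lemma \ref{surface}, noting that
\[
 \frac2{\sqrt{10}}<\frac1{\sqrt{10}}+\frac13<\frac{13}{20}.
\]
The surfaces of degree between $10$ and $\epsilon^{-2}$ contribute $O(MX^{13/20})$. Those of larger degree contribute $O(R^\epsilon(M^4+M^2X^{1/3}))$. This proves the first bound in \eqref{slice}. For the second, cut $f=0$ by the $O(X)$ hyperplanes on which $u_4$ is an integer in $[-X,X]$. By (c), the components which matter have degree exactly $10$, so they contribute $O(X^{1+13/20})$.

\emph{Averaging over slices.} Let $x\in Y\cap\cL$ have $|x|\le1$, and let $\mathbf y\in\cF$ be good for $x$. Then $x$ is counted by $J$ for each of the $\gg X^4$ base points $x_0=x-\sum u_iy_i$ with $|u_i|\le X$. All these base points have norm at most some constant $C_2$. Hence
\[
 \#\{x\in Y\cap\cL:|x|\le1\}\ll X^{-4}\,\#\{x_0\in\cL:|x_0|\le C_2\}\max_{x_0,\mathbf y}J.
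\]
Each $x$ has at most $m=\#(\Lambda\cap2K)$ integer lifts in $K$. On the other hand $A,B,C\in K$. So each $x_0$ has an integer lift in a bounded dilate of $K$, and hence at least $m$ lifts in a slightly larger dilate. Therefore
\[
 m\,\#\{x_0\in\cL:|x_0|\le C_2\}\ll\vol(K).
\]
The lemma now follows from \eqref{slice}.
\end{proof}

We next show that small $\sigma$ and large $\gamma$ are rare. Proportions are taken among all integer points of $\cB'$.

\begin{lemma}\label{short}
If $s+2\theta+\eta\le2$, the proportion of triples with $\sigma\le s$ is $O(R^{7s-10+10\theta})$.
\end{lemma}

\begin{proof}
Put $w_{ij}=R^{\beta_i+\beta_j}$. These weights have product $1$, and each is at least $R^{-\theta}$. Measure matrices by the norm $\max|a_{ij}|/w_{ij}$. The $k$th matrix then ranges over a ball of radius $R^{1+\alpha_k}$.

Consider the primitive $\xi$ with $\max|\xi_{ij}|w_{ij}\asymp R^z$, where $-\theta\le z\le s-1-\alpha_4$. There are $O(R^{10(z+\theta)})$ of them. The lattice of integer matrices orthogonal to $\xi$ has rank $9$, and its covolume in this norm is $\asymp R^z$. It contains nine independent vectors which are each supported on at most two coordinates and have entries among the $\pm\xi_{ij}$. These have norm $O(R^{z+2\theta})$, and $z+2\theta\le1-\eta\le1+\alpha_k$. So the proportion of $k$th matrices orthogonal to $\xi$ is $O(R^{-1-\alpha_k-z})$.

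Multiplying over $k=1,2,3$ and summing over $\xi$ gives $O(R^{7z+10\theta-3+\alpha_4})$. Now sum over dyadic values of $R^z$, and use $\alpha_4\ge0$.
\end{proof}

\begin{lemma}\label{content}
Let $g=R^\gamma$ be a positive divisor of $D$. The proportion of triples for which $F$ has content $g$ is $O(R^{\epsilon-\min(\gamma/2,\,2r)})$.
\end{lemma}

\begin{proof}
Let $q$ be the radical of $g$. As $D$ is a quintic field discriminant, $v_p(D)\le4$ for $p>5$, and $v_p(D)$ is bounded for $p\le5$. So $q\gg g^{1/4}$.

The coefficients of $\Disc$, viewed as a polynomial in $E$, are forms in $(A,B,C)$. They have no common factor, because $\Disc$ is irreducible. They therefore define a cone $\mathcal Z\subset\bA^{30}$ of codimension at least $2$. Fix a primitive sublattice of $\bZ^{30}$ of rank $2$ whose complex span meets $\mathcal Z$ only at $0$. The same holds over $\overline{\mathbb F}_p$ for all but finitely many $p$. For such $p$, each translate of this plane meets $\mathcal Z$ modulo $p$ in $O(1)$ points, since the intersection has no points at infinity.

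Hence a square of side $R^r$ in any translate of the sublattice contains $O(q^\epsilon(R^r/q+1)^2)$ triples whose content is divisible by $q$. All sides of $\cB'$ are at least $R^r$. Averaging over translates, the proportion in question is $O(q^\epsilon(q^{-1}+R^{-r})^2)$.
\end{proof}

We can now finish the proof of Proposition \ref{boxprop}. We must show that
\begin{equation}\label{goal}
 R^{-40}N(t)\ll R^{\Delta-\frac92+\epsilon}.
\end{equation}
If $\Delta+\frac73(1-\theta)\ge\frac92$, this follows from the second bound of Lemma \ref{fibre} with $s=1-\theta$.

Otherwise $\Delta<\frac92$, and \eqref{basic} gives $4\eta+\frac83\theta<\frac{13}6$. In particular $8\eta+\theta<\frac{13}3$. Put
\[
 s_0=\frac{10}7\Big(1-\frac{2\Delta}9\Big),\qquad\text{so that}\qquad 0<s_0\le\frac{10}7,\qquad\frac{63}{20}s_0=\frac92-\Delta.
\]
We need three inequalities:
\begin{equation}\label{three}
 s_0+2\theta+\eta\le2,\qquad7s_0-10+10\theta\le0,\qquad\frac43r\ge\frac{49}{60}s_0.
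\end{equation}
For the first, \eqref{basic} bounds the left side by $\frac{10}7+\frac{26}{63}\theta$, and $\theta\le1$. The second follows from $\Delta\ge5\theta$. The third is equivalent to $r+\frac7{36}\Delta\ge\frac78$, and by \eqref{basic},
\[
 r+\frac7{36}\Delta\ge1-\frac{8\eta+\theta}{36}>\frac{95}{108}>\frac78.
\]

If a triple contributes to $N(t)$, then it is nondegenerate and $R^\gamma$ divides $D$. Put $s=\min(\sigma,s_0)$. Sort the contributing triples by the value of $R^\gamma$ and the dyadic size of $R^s$. There are $O(R^\epsilon)$ classes. By Lemmas \ref{short} and \ref{content} and the first two inequalities in \eqref{three}, the proportion of triples in a class is $O(R^{\epsilon-\mu})$, where
\[
 \mu=\max\Big(7(s_0-s),\ \min\big(\tfrac\gamma2,2r\big)\Big).
\]

Suppose that $\gamma/2\le2r$. A convex combination of the two entries gives
\[
 \mu\ge\frac9{20}\cdot7(s_0-s)+\frac{11}{20}\cdot\frac\gamma2\ge\frac{63}{20}(s_0-s)+\frac\gamma{15}.
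\]
By the first bound of Lemma \ref{fibre}, the class contributes $O(R^{\epsilon-63s_0/20})$ to $R^{-40}N(t)$.

Suppose instead that $\gamma/2>2r$. The last inequality in \eqref{three} gives
\[
 \mu\ge\frac13\cdot7(s_0-s)+\frac23\cdot2r\ge\frac73(s_0-s)+\frac{49}{60}s_0=\frac{63}{20}s_0-\frac73s.
\]
By the second bound of Lemma \ref{fibre}, the class again contributes $O(R^{\epsilon-63s_0/20})$.

Summing over the classes gives \eqref{goal}. This proves Proposition \ref{boxprop}, and with it Theorem \ref{main}. \qed

\end{document}
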